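\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{ther}{Theorem}
\newtheorem*{claim}{Claim}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{notation}{Notation}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\C{\mathbf{C}}
\def\F{\mathbf{F}}
\def\J{\mathbf{J}}
\def\CP{\mathbf{CP}}
\def\LL{\mathcal{L}}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SW}{SW}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Twisting and Gauge Theory]{Twisting and Gauge Theory: Yang-Mills Invariants beyond Seiberg-Witten}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $M$ be the exterior of the right-handed trefoil. A $4$-manifold containing $S^1\times M$ can be altered by removing that piece and putting it back with a Dehn twist along the longitude of $M$. We call this operation \emph{twisting}. Our interest in it comes from Ruberman's study~\cite{ruberman} of another regluing, genus-$2$ mutation, which he proposed as an operation that would preserve the $\SU(2)$ invariants of a $4$-manifold and change those based on $\SU(3)$. The question behind that proposal is whether one gauge theory can see something about a closed $4$-manifold that another misses. The evidence since then has suggested that Yang-Mills theory sees nothing that the Seiberg-Witten equations do not. Witten's conjecture~\cite{witten,feehan-leness} expresses the Donaldson invariants in terms of the Seiberg-Witten invariants, and Mari\~no and Moore~\cite{marino-moore} predict the same for the higher rank invariants, which were later constructed by Kronheimer~\cite{kronheimer}. We know of no earlier pair of homeomorphic closed $4$-manifolds that is distinguished by a Yang-Mills invariant and not by its Seiberg-Witten counterpart.

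We will show that twisting produces such pairs. They have infinite cyclic fundamental group, and for such manifolds each theory supplies a vector space in addition to its numerical invariants. Cut the manifold along a non-separating hypersurface $Y$, obtaining a cobordism from $Y$ to itself and so an endomorphism $F$ of the Floer homology of $Y$. The \emph{stable Floer homology} is the image of a high power of $F$, together with the automorphism that $F$ induces on it. It does not depend on $Y$; precise definitions are in section~\ref{stablesec}.

\begin{ther}\label{main}
For every $n\geq1$ there are closed symplectic $4$-manifolds $X_0,\dots,X_n$, each obtained from the one before by twisting, and all homeomorphic to
$$(S^1\times S^3)\,\#\,(2n+2)\CP^2\,\#\,(10n+10)\overline{\CP}{}^2,$$
with the following properties.
\begin{enumerate}
\item[(a)] Any two are related by a homeomorphism that matches their Seiberg-Witten and Bauer-Furuta invariants, and those of all their finite covers.
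\item[(b)] This homeomorphism also matches the stable monopole Floer homology, in characteristic $2$, of the manifolds and of all their finite covers.
\item[(c)] No two are diffeomorphic. They are distinguished by the dimension of their stable instanton Floer homology with $\Z/2$ coefficients. For $n=1$ this is at most $6$ for $X_0$ and at least $10$ for $X_1$.
\end{enumerate}
\end{ther}

Thus the Yang-Mills invariants of a closed $4$-manifold are not all determined by their Seiberg-Witten counterparts. There is no conflict with Witten's conjecture, which concerns rational information. The extra information comes from the mod $2$ homology of $\SO(3)$, the space of gluing parameters for irreducible connections. The corresponding space for monopoles is a circle.

Fintushel and Stern~\cite{fs:same} found non-diffeomorphic symplectic manifolds with equal Seiberg-Witten invariants, and distinguished them by the Seiberg-Witten invariants of their covers. The work closest to ours is that of Levine, Lidman and Piccirillo~\cite{llp}. They used self-cobordisms inducing isomorphisms on Heegaard Floer homology to show that knot surgery~\cite{fs:knots} on certain manifolds with $\pi_1=\Z$ remembers the dimension of knot Floer homology. They also observed that their strategy is available for instantons and monopoles. We take that strategy from them; it has roots in work of Gadgil~\cite{gadgil} and Fr\o yshov~\cite{froyshov}. Here it is applied to knots that knot Floer homology, graded by the Alexander grading, cannot separate. In dimension $3$, $2$-torsion in framed instanton homology was found by Bhat~\cite{bhat} and studied further by Li and Ye~\cite{li-ye} and by Ghosh and Miller Eismeier~\cite{gme}, and Ye~\cite{ye} has treated the singular instanton homology of dual knots. The $3$-dimensional inequality that we need (Theorem~\ref{gap}) is of the same kind as their results, and we give it a short direct proof.

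Two limitations should be stated. The method needs $b_1>0$, and says nothing about simply connected manifolds. Also, our assertions about Seiberg-Witten theory concern the invariants named in (a) and (b).

\begin{notation}
Manifolds are smooth and oriented, and $\F=\Z/2$. The letter $w$ denotes a Hermitian line bundle, and $w\cdot S$ is its degree on a surface $S$. On a closed connected $3$-manifold $Y$, we call $w$ \emph{admissible} if $w\cdot S$ is odd for some $S$. Then $I(Y,w)$ is the instanton Floer homology, with coefficients in $\F$, of $\mathrm{U}(2)$ connections with determinant $w$ modulo gauge transformations of determinant one~\cite{braam-donaldson,donaldson:book}. It has a relative $\Z/8$ grading and is functorial for cobordisms carrying a line bundle. Up to isomorphism, the groups and maps depend only on $c_1(w)$ mod $2$.
\end{notation}

\section{Twisting and Floer Homology}

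Let $K$ be the right-handed trefoil, with meridian $\mu$ and longitude $\lambda$, and let $K^*$ be the core of $+1$ surgery on $K$. This is a knot in the Poincar\'e sphere with the same exterior $M$ and the same longitude, but with meridian $\mu\lambda$. Both knots are fibered, with Alexander polynomial $\Delta(t)=t-1+t^{-1}$. Twisting will have the effect of replacing $K$ by $K^*$. In this section we attach a number $d$ to each knot, and show that $d(K)<d(K^*)$.

The main tool is Floer's exact triangle~\cite{braam-donaldson}, in the form proved by Scaduto~\cite[Theorem 2.1]{scaduto}. Let $Y_0$ contain a knot with exterior $Q$, let $Y_1$ and $Y_2$ be the results of surgery with framings $f$ and $f+1$, and let $W_i$, for $i\in\Z/3$, be the surgery cobordism from $Y_i$ to $Y_{i+1}$. Each class $\omega\in H_1(Q;\F)$ determines bundles on the $Y_i$ and $W_i$, which agree over $Q$. If the three bundles on the $Y_i$ are admissible, then the maps $I(W_i)$ form an exact triangle.

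We will need to prescribe one of the bundles. Adding $\omega'$ to $\omega$ changes the class of the bundle on $W_i$ by the dual of $\omega'\times[0,1]$. Since $W_i$ is the union of $Q\times[0,1]$ and a $4$-ball, we have $H^2(W_i;\F)\cong H^2(Q,\partial Q;\F)\cong H_1(Q;\F)$. Hence every bundle on any one of the $W_i$ occurs in some triangle. The same holds for any one of the $Y_i$, because $H_1(Q)\to H_1(Y_i)$ is onto.

\subsection{The basic manifolds}

\begin{construction}\label{ydef}
On $T^2$, draw disjoint parallel essential curves $a_1,\dots,a_n$, and a curve $b$ meeting each of them once. Remove an open disk centered at a point $p_i$ from each of the $n$ complementary squares, and call the result $P$. Let $m$ be the circle factor of $P\times S^1$. Given a list $\J=(J_1,\dots,J_n)$ of knots in homology spheres, glue the exterior of $J_i$ to the $i$th boundary component of $P\times S^1$, with the meridian going to $m$ and the longitude to the boundary circle of $P$. Call the result $Y(\J)$.
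\end{construction}

If all the $J_i$ are unknots, then $Y(\J)=T^3$. For $n=1$ this is the manifold used by Floer, and by Kronheimer and Mrowka~\cite{km:sutures}, to define knot homology groups. The tori $u_i=a_i\times S^1$ all represent one class $u$. A basis of $H_2(Y(\J))$ is given by $u$, the torus $v=b\times S^1$, and the union $\Sigma$ of $P$ with Seifert surfaces for the $J_i$.

\begin{lemma}\label{ddef}
The number $d(\J)=\frac12\dim I(Y(\J),w)$ is the same for all $w$ with $w\cdot u$ odd, and $d(\J)=\prod_i d(J_i)$.
\end{lemma}
\begin{proof}
The Dehn twists along $u_1$ in the directions $a_1$ and $m$ act on $H_2(Y(\J);\F)$ by adding $u$ to $v$ and to $\Sigma$, respectively. They therefore permute the four classes in $H^2(Y(\J);\F)$ that are odd on $u$ transitively.

Tensoring with the real line bundle dual to $u$ is an involution of the Floer complex, of degree $4$ because $w\cdot u$ is odd. So $d(\J)$ is the dimension of the homology of the quotient complex. Floer's excision theorem~\cite{braam-donaldson}, \cite[Theorem 5.6]{km:unknot} concerns these quotients. It says that if two $3$-manifolds are cut along tori on which $w$ is odd, and are reglued crosswise, then the quotient homology of the result is the tensor product of those of the two manifolds. Applied along $u_1$ to $Y(J_1,\dots,J_{n-1})$ and $Y(J_n)$, this operation produces $Y(\J)$.
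\end{proof}

\subsection{Counting representations}

\begin{lemma}\label{trefoil}
For the trefoil, $1\le d(K)\le3$.
\end{lemma}
\begin{proof}
Take $w$ dual to $b$, and write $a=a_1$. A critical point of the Chern-Simons function on $Y(K)$ is given, up to conjugacy, by a representation $\rho:\pi_1(M)\to\SU(2)$ and unit quaternions $A,B$ with
$$[A,\rho(\mu)]=-1,\qquad [B,\rho(\mu)]=1,\qquad [A,B]=\rho(\lambda).$$
By the first relation there is a conjugation, unique up to sign, after which $\rho(\mu)=\mathbf{i}$ and $A=\mathbf{j}$. The other relations then say that $B$ is complex and that $B^{-2}=\rho(\lambda)$. The critical set is thus a double cover of $R=\{\rho:\rho(\mu)=\mathbf{i}\}$, and the covering involution $B\mapsto-B$ is the one used in Lemma~\ref{ddef}.

The irreducible characters of the trefoil form an open arc, on which $\tr\rho(\mu)\in(-\sqrt3,\sqrt3)$ is a coordinate and $H^1(M;\ad\rho)$ is the tangent line~\cite{klassen}. So $R$ consists of one abelian representation and one circle of irreducibles. Since $\rho(\lambda)$ is constant on the circle, the double cover is trivial.

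We check that the critical set is Morse-Bott. Cohomology is taken with adjoint coefficients. We have $H^0(\partial M)=\R$ and $H^1(\partial M)=\R^2$. The group $H^1(M)$ is one-dimensional, also at the abelian representation, because $\Delta(-1)\neq0$. In both cases its generator changes the eigenvalue of $\mu$. Let $\R_-$ be the local system on $T^2$ in which $a$ acts by $-1$ and $b$ acts trivially. The spectral sequence of $P\times S^1\to P$ gives $H^0(P\times S^1)=0$ and $H^1(P\times S^1)=H^1(P;\R_-)=\R$. Since $H^1(T^2;\R_-)=0$, this line injects into $H^1(\partial M)$, and its image preserves the eigenvalue of $\mu$. The two lines in $H^1(\partial M)$ are therefore transverse. By the Mayer-Vietoris sequence, $H^1(Y(K))$ is the cokernel of $H^0(M)\to H^0(\partial M)$, which is $0$ at the isolated points and $\R$ along the circles.

After a small perturbation, the quotient complex has three generators.
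\end{proof}

\subsection{Connected sums of torus bundles}

The next result is where characteristic $2$ enters. The use of determinant lines to detect the torsion in a gluing parameter goes back to Donaldson~\cite{donaldson:connections}; see also~\cite{fs:torsion}.

\begin{theorem}\label{sixteen}
Let $Y_1$ and $Y_2$ be torus bundles over the circle, with fibers $R_1$ and $R_2$. Let $w$ be a line bundle on $Y=Y_1\#Y_2$ that is odd on both fibers. Then $\dim I(Y,w)=16$.
\end{theorem}
\begin{proof}
On a torus with odd determinant there is one projectively flat connection. It is irreducible, and its adjoint cohomology vanishes. It has two extensions over $Y_i$, both nondegenerate, which differ by the real line bundle dual to $R_i$. So the critical set of $Y$ consists of four copies of the space $\SO(3)=\SU(2)/\pm1$ of gluing parameters. It is Morse-Bott, by the Mayer-Vietoris sequence.

Choose a small regular holonomy perturbation whose restriction to each component is a Morse function with one critical point $e_i$ of each index $i=0,1,2,3$. The Floer complex then has $16$ generators, and we must show that $\partial=0$.

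The four components are permuted transitively by automorphisms of the adjoint bundle. The mapping torus of such an automorphism is an $\SO(3)$ bundle over $S^1\times Y$, with charge $\kappa=-p_1/4\in\frac12\Z$ and index $8\kappa$. Consequently a moduli space of trajectories from a generator $e_i$ to a generator $e_j$, on the same component or another, has dimension
\begin{equation}\label{dimension}
8\kappa+i-j,\qquad \kappa\in\tfrac12\Z .
\end{equation}
Here $\kappa$ is the drop in the Chern-Simons function, up to an error that tends to zero with the perturbation. The moduli space is therefore empty if $\kappa<0$. If $\kappa=0$, then by Uhlenbeck compactness the trajectories stay near a single component. There, as usual in Morse-Bott theory, they are identified with the gradient lines of the Morse function.

If $i\geq1$, then \eqref{dimension} can equal $1$ for a nonempty moduli space only when $\kappa=0$. The Morse differential of $\SO(3)=\mathbf{RP}^3$ vanishes mod $2$, so $\partial e_1=\partial e_2=\partial e_3=0$. It remains to treat $\partial e_0$, which could involve generators $e_3$ with $\kappa=\frac12$.

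\begin{claim}
There is a complex line bundle $\LL$ on the space $\mathcal{B}^*$ of irreducible connections on $Y$ modulo gauge such that $c_1(\LL)$ is nonzero mod $2$ on each critical component.
\end{claim}
\begin{proof}[Proof of Claim]
Let $\LL_i$ be the determinant line of the $\bar\partial$ operator on $R_i$, coupled to the $\mathrm{U}(2)$ connection. It is an equivariant line bundle on the space of connections. The numerical index of the operator is $w\cdot R_i$, so the gauge transformation $-1$ acts on $\LL_i$ by $-1$. Hence $\LL=\LL_1\otimes\LL_2$ descends to $\mathcal{B}^*$.

A critical component consists of the connections $A_g$, for $g\in\SU(2)$, made by gluing two fixed connections using $g$. Their restrictions to $R_1$ and $R_2$ do not depend on $g$, and this trivializes the pullback of $\LL$ to $\SU(2)$. The isomorphism from $A_g$ to $A_{-g}$ is $+1$ on the first summand and $-1$ on the second, so it acts by $-1$ on $\LL$. Thus $\LL$ restricts to $\SU(2)\times_{\pm1}\C$. The mod $2$ Chern class of this bundle is the square of the generator of $H^1(\mathbf{RP}^3;\F)$.
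\end{proof}

Choose a generic section of $\LL$. Define an operator $\Phi$ of degree $-2$ by counting the trajectories in $2$-dimensional moduli spaces whose value at time $0$ lies in its zero set (compare~\cite[\S7.3]{donaldson:book}). There are no reducibles, and there is no bubbling in dimension $3$, so $\Phi$ is a chain map. By \eqref{dimension}, only trajectories with $\kappa=0$ contribute to $\Phi(e_2)$. They sweep out the mod $2$ cycle $\mathbf{RP}^2$ in the component of $e_2$, so the claim gives $\Phi(e_2)=e_0$. Therefore
$$\partial e_0=\partial\Phi(e_2)=\Phi(\partial e_2)=0.\qedhere$$
\end{proof}

\subsection{The effect of twisting}

\begin{theorem}\label{gap}
$d(K^*)\geq5$. In particular, $d(K^*)>d(K)\geq1$.
\end{theorem}
\begin{proof}
Regard $\lambda$ as a knot in $Y(K)$, framed by the torus $\partial M$ on which it lies. Surgery with framing $\pm1$ changes the gluing along this torus by a Dehn twist about $\lambda$, so one of the two signs gives $Y(K^*)$. Surgery with framing $0$ compresses the torus, and gives the connected sum of the fillings of $M$ and $P\times S^1$ along $\lambda$. This is $S^3_0(K)\#T^3$.

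The first summand is a torus bundle, since $K$ is a fibered knot of genus one. The second is a torus bundle with fiber $u_1$. Choose $w$ on the connected sum to be odd on both fibers, and take an exact triangle in which it occurs. The torus $u_1$ is disjoint from $\lambda$, so the bundles on $Y(K)$ and $Y(K^*)$ are also odd on $u$. Exactness and Theorem~\ref{sixteen} give $2d(K)+2d(K^*)\geq16$. Now apply Lemma~\ref{trefoil}.
\end{proof}

\begin{remark}
With rational coefficients each $\SO(3)$ contributes at most $2$ to the dimension, and the argument gives nothing.
\end{remark}

\section{Twisting of $4$-manifolds}

The products $S^1\times Y(\J)$ have different fundamental groups. We will kill $\pi_1(Y(\J))$ by fiber sums, in the manner of Gompf~\cite{gompf}, and show that the Floer homology of $Y(\J)$ survives.

\subsection{The examples}

From now on each $J_i$ is $K$, $K^*$ or the unknot. Let $E$ be the complement of a neighborhood of a regular fiber in the rational elliptic surface $E(1)$. It is simply connected, and its intersection form is negative semidefinite.

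\begin{construction}
In $(\R/\Z)\times Y(\J)$, form the fiber sum with a copy of $E(1)$ along each of the $n+1$ disjoint tori $\{\frac13\}\times u_i$ and $\{\frac23\}\times v$. Call the result $X(\J)$. Write $Z$ for $X(\J)$ when all the $J_i$ are unknots. Write $X_j$ for $X(\J)$ when the first $j$ knots are $K^*$ and the others are $K$.
\end{construction}

Thus $X_{j+1}$ is obtained from $X_j$ by twisting. Also, $X(\J)$ is obtained from $Z$ by knot surgery along the tori $T_i=S^1\times\{p_i\}\times S^1$. We write $X^{(N)}$ for the $N$-fold cyclic cover of $X$. The preimage of $T_i$ in $Z^{(N)}$ is a single torus, again denoted $T_i$, and $X(\J)^{(N)}$ is obtained by knot surgery along these.

\begin{lemma}\label{topology}
Each $X(\J)$ is symplectic and has the homeomorphism type stated in Theorem~\ref{main}. Collapsing the knot exteriors to solid tori gives a homotopy equivalence $X(\J)\to Z$, and there is a homeomorphism with the same effect on the second homology of all covers. The classes $u$ and $v$ are part of a basis of $H_2(Z)$, and the classes $T_i$ are linearly independent.
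\end{lemma}
\begin{proof}
The projection $\theta:P\times S^1\to S^1$ extends to a fibration of $Y(\J)$. Choose a closed $2$-form $\Omega$ that is positive on the fibers and is pulled back from $P$ on $P\times S^1$. Choose a closed $1$-form $\gamma$ on $T^2$ that vanishes near the removed disks and restricts to a nowhere zero form on each $a_i$ and on $b$. Let $s$ be the coordinate on $\R/\Z$. For small $\epsilon>0$, the form $ds\wedge d\theta+\Omega+\epsilon\,\gamma\wedge d\theta$ is symplectic, and so are the $n+1$ tori. The fiber sum is then symplectic by~\cite{gompf}.

The fiber sums kill $a_1,\dots,a_n$, $b$ and $m$, which normally generate $\pi_1(P\times S^1)$. The peripheral subgroup of each knot exterior normally generates its fundamental group. So $\pi_1(X(\J))=\Z$. A knot exterior maps to the solid torus by a homology equivalence that is the identity on the boundary. By the Mayer-Vietoris sequence, the resulting map $X(\J)\to Z$ is a homology equivalence on universal covers, and hence a homotopy equivalence. For closed smooth manifolds with $\pi_1=\Z$, an isometry of equivariant intersection forms is induced by a homeomorphism~\cite[10.7A]{freedman-quinn}, \cite{stong-wang}.

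Let $a'$ and $b'$ be parallel copies of $a_1$ and $b$. Summing the tori $S^1\times b'\times\{\mathrm{pt}\}$ and $S^1\times a'\times\{\mathrm{pt}\}$ with sections of the copies of $E(1)$ gives classes $u'$ and $v'$. With suitable orientations, $u\cdot u'=v\cdot v'=1$ and $u\cdot v'=v\cdot u'=0$. Next, take the annulus in $\{\frac13\}\times T^2\times\{\mathrm{pt}\}$ that contains $p_i$ and is bounded by consecutive curves $a_k$. Capping its ends by $2$-chains in the copies of $E$ gives a cycle that meets $T_i$ once and misses the other $T_k$. This proves the last statement.

Finally, $b_2=\chi=12(n+1)$ and $\sigma=-8(n+1)$, and the form is odd because $v'\cdot v'=-1$. Since $b_2-|\sigma|\geq6$, the manifold is homeomorphic to the connected sum of $S^1\times S^3$ with a simply connected manifold~\cite{hambleton-teichner}. Freedman's classification identifies the latter.
\end{proof}

We use these maps to identify the homology groups of the different $X(\J)$, and of their covers.

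\subsection{Stable Floer homology}\label{stablesec}

Let $X$ be a closed $4$-manifold with $\pi_1(X)=\Z$. A \emph{cross-section} is a connected oriented hypersurface $Y$ dual to a chosen generator of $H^1(X)$. Cutting along $Y$ gives a cobordism $W$ from $Y$ to itself. The \emph{stable part} of an endomorphism $F$ of a finite-dimensional vector space is $\bigcap_k\operatorname{im}F^k$, with the automorphism induced by $F$.

\begin{defn}
Let $w$ be a line bundle on $X$ that is admissible on a cross-section $Y$. The \emph{stable instanton homology} $I^\infty(X,w)$ is the stable part of the endomorphism $I(W,w)$ of $I(Y,w)$.
\end{defn}

In the monopole version, a local system keeps track of the spin$^c$ structures. Let $\Lambda$ be the Novikov field of series $\sum c_it^{r_i}$, with $c_i\in\F$ and real exponents $r_i\to\infty$. Let $h\in H_2(X;\R)$ be \emph{generic}, meaning that $h\cdot x\neq0$ for all nonzero $x\in H_2(X;\Z)$. Represent $h$ by a cycle $\nu$ transverse to $Y$, and put $\eta=\nu\cap Y$. These define a local system $\Gamma_\eta$ with fiber $\Lambda$, and an endomorphism $HM(W;\Gamma_\nu)$ of the reduced monopole Floer homology $HM(Y;\Gamma_\eta)$; see~\cite{km:book} and~\cite[\S2]{km:sutures}. The reduced group is the image of the map $j_*$ of~\cite{km:book}, and is finite-dimensional.

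\begin{defn}
The \emph{stable monopole homology} $HM^\infty(X,h)$ is the stable part of $HM(W;\Gamma_\nu)$.
\end{defn}

\begin{lemma}\label{invariance}
Up to isomorphism, $I^\infty(X,w)$ depends only on $(X,w)$, and $HM^\infty(X,h)$ only on $(X,h)$.
\end{lemma}
\begin{proof}
Let $Y$ and $Y'$ be cross-sections, both admissible in the instanton case, with endomorphisms $F$ and $F'$. In the universal cover, choose a lift of $Y$, a lift of $Y'$ lying entirely beyond it, and $k$ so large that the $k$th translate of the first lift lies beyond the second. The two regions between these three hypersurfaces induce maps $A$ and $B$. The composition law gives
$$AF=F'A,\qquad BA=F^k,\qquad AB=(F')^k.$$
So $A$ is an isomorphism of stable parts. A homologous cycle $\nu$ gives a conjugate endomorphism. Changing the sign of the generator of $H^1(X)$ replaces $F$ by its transpose.
\end{proof}

\subsection{Yang-Mills invariants}

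\begin{theorem}\label{yangmills}
If $w$ is a line bundle on $X(\J)$ with $w\cdot u$ and $w\cdot v$ both odd, then $\dim I^\infty(X(\J),w)=2\prod_i d(J_i)$.
\end{theorem}
\begin{proof}
Use the cross-section $\{0\}\times Y(\J)$. By Lemma~\ref{ddef}, it is enough to show that $I(W,w)$ is an isomorphism.

A fiber sum with $E(1)$ along a torus $R\subset Y$ replaces the trivial $R$-bundle over a square in $[0,1]\times Y$ by a Lefschetz fibration with $12$ critical points. So $W$ is a composite of $12(n+1)$ elementary cobordisms. In each of them a $2$-handle is attached along an essential curve $c$ in a torus $R$, with framing $-1$ relative to $R$. The torus represents $u$ or $v$, so $w$ is odd on it.

Place this cobordism, with its given bundle, in an exact triangle. The third manifold is obtained by surgery on $c$ with framing $0$. In it, $R$ compresses to a $2$-sphere, homologous to a parallel copy of $R$ that misses $c$. The bundle on the third manifold is therefore odd on a sphere. It is admissible and has no projectively flat connections, so its Floer homology vanishes. Hence each elementary cobordism induces an isomorphism.
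\end{proof}

\subsection{Seiberg-Witten invariants}

The cohomology of our manifolds has no torsion, so their Seiberg-Witten invariants are recorded by $\SW_X=\sum_{\mathfrak{s}}\SW(X,\mathfrak{s})e^{c_1(\mathfrak{s})}$. We identify $H^2$ with $H_2$. The overall sign depends on a homology orientation, which we choose as convenient.

\begin{theorem}\label{numerical}
For all $j$ and $N$,
\begin{align}
\SW_{X_j^{(N)}}&=\SW_{Z^{(N)}}\cdot\prod_{i=1}^n\Delta(e^{2T_i}),\label{knotformula}\\
\SW_Z&=(e^u-e^{-u})^n(e^v-e^{-v}).\label{zformula}
\end{align}
The Bauer-Furuta invariants of $X_j^{(N)}$ are also independent of $j$.
\end{theorem}
\begin{proof}
Taubes' product formula~\cite{taubes:tori} says that $\SW$ is multiplicative under gluing along $3$-tori, provided that some real degree $2$ cohomology class is nonzero on each of them. By Meng and Taubes~\cite{meng-taubes}, a piece $S^1\times Q$ contributes the Milnor torsion of $Q$, with the variable of a loop $\ell$ replaced by $e^{2[S^1\times\ell]}$. The piece $E$ contributes $1$. Replacing a solid torus by the exterior of a knot in a homology sphere multiplies the torsion by the Alexander polynomial. This gives \eqref{knotformula}, which is the formula of Fintushel and Stern~\cite{fs:knots}.

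For \eqref{zformula}, use $m$ as the circle factor. The complement in $Z$ of the copies of $E$ is $S^1\times Q$, where $Q$ is the exterior in $(\R/\Z)\times T^2$ of the curves $\{\frac13\}\times a_i$ and $\{\frac23\}\times b$. The tori $s=0$ and $s=\frac12$ cut $Q$ into two products of a planar surface with a circle. The surfaces have Euler characteristics $-n$ and $-1$, and the circles are $a_1$ and $b$. So the torsion of $Q$ is $(a_1-1)^n(b-1)$ up to a unit, and symmetrizing gives \eqref{zformula}.

Since $b^+>b_1+1$, the Bauer-Furuta invariant of a spin$^c$ structure whose moduli space has dimension at most $0$ is determined by its Seiberg-Witten invariant~\cite{bauer-furuta}. We show that all the others vanish. Cut $X_j^{(N)}$ along the $3$-tori bounding the copies of $E$ and of $S^1\times M$. If $c_1(\mathfrak{s})$ is nonzero on one of these, then the equations have no solutions for a metric with a long flat neck~\cite{km:thom}, and the invariant vanishes. Otherwise $c_1(\mathfrak{s})$ is dual to a sum of real cycles lying in the pieces. Each piece other than $E$ is the product of a circle with a $3$-manifold whose second homology comes from its boundary: either $M$, or the exterior in $T^3$ of a link that spans $H_1(T^3)$. The intersection form of such a piece is zero. Hence $c_1(\mathfrak{s})^2\le0=2\chi+3\sigma$, and the dimension is at most $0$.
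\end{proof}

The stable monopole homology adds nothing to this, because the Floer homology of the cross-section is as small as \eqref{knotformula} allows.

\begin{theorem}\label{monopole}
Let $h\in H_2(Z^{(N)};\R)$ be generic. Then $HM^\infty(X_j^{(N)},h)$ has dimension $3^n$. Its automorphism has the $3^n$ distinct eigenvalues
$$c\cdot t^{2h\cdot(k_1T_1+\dots+k_nT_n)},\qquad k_i\in\{-1,0,1\},$$
where $c\in\Lambda$ is nonzero and independent of $j$.
\end{theorem}
\begin{proof}
Let $Y=Y(\J)$ be the standard cross-section, and $F=HM(W;\Gamma_\nu)$. We first show that $\dim HM(Y;\Gamma_\eta)=3^n$.

We have $\eta\cdot u=\pm h\cdot u\neq0$. So the genus one excision theorem~\cite[Theorem 3.2]{km:sutures} applies along the $u_i$. It expresses $HM(Y;\Gamma_\eta)$ as a tensor product with one factor for each $Y(J_i)$, whose cycle is a nonzero multiple of $b$, and one factor for $T^3$, which carries the remaining components of $\eta$. The last factor is $\Lambda$. The others are the monopole knot homologies of the $J_i$ \cite[\S5]{km:sutures}, and these have the same dimensions as the groups $\widehat{HFK}(J_i;\F)$ \cite{klt,lekili}. Both $K$ and $K^*$ lie in L-space homology spheres and have nontrivial integral L-space surgeries. For such a knot, $\dim\widehat{HFK}$ is the number of terms in the Alexander polynomial~\cite{os:lens,rasmussen}. Here this is $3$.

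Next we use the non-separating form of the gluing theorem. If $b^+(X)>1$ and $[\eta]\neq0$, then
\begin{equation}\label{trace}
\tr HM(W;\Gamma_\nu)=\sum_{\mathfrak{s}}\SW(X,\mathfrak{s})\,t^{c_1(\mathfrak{s})\cdot[\nu]}\quad\text{in }\Lambda .
\end{equation}
Indeed, over $\Lambda$ the local system can be exchanged for a non-exact perturbation~\cite[Chapter VIII]{km:book}. There are then no reducibles on $Y$, and stretching the neck gives the trace as in~\cite[\S2.5 and Lemma 2.8]{km:sutures}. (For a rational homology sphere the corresponding formula is due to Fr\o yshov~\cite{froyshov}.)

For $Z^{(N)}$ the cross-section is $T^3$, so the endomorphism is multiplication by a scalar $c$. Since $Z^{(N)}$ is symplectic, one of its Seiberg-Witten invariants is $\pm1$ \cite{taubes:symplectic}. As $h$ is generic, \eqref{trace} shows that $c\neq0$. Now apply \eqref{trace} to the $l$-fold covers of $Z^{(N)}$ and $X_j^{(N)}$, with the preimage of $\nu$, and compare the results using \eqref{knotformula}. This gives
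$$\tr F^l=c^l\prod_{i=1}^n\left(t^{2l\,h\cdot T_i}+1+t^{-2l\,h\cdot T_i}\right)\qquad(l\geq1).$$
The right side is the sum of the $l$th powers of the $3^n$ elements in the statement. These are nonzero, and they are distinct because the $T_i$ are independent. The sequences $(x^l)_{l\geq1}$, for distinct nonzero $x$ in the algebraic closure of $\Lambda$, are linearly independent. So each of these elements is an eigenvalue of $F$. By the dimension count there are no others, and each is simple.
\end{proof}

\subsection{Comparison of the two theories}

\begin{proof}[Proof of Theorem~\ref{main}]
Lemma~\ref{topology} provides the symplectic forms and the homeomorphisms. Parts (a) and (b) are Theorems~\ref{numerical} and~\ref{monopole}.

Suppose that $f:X_j\to X_k$ is a diffeomorphism. It preserves orientation, since the signature is nonzero. Regard $\SW$ as a real function on $H_2(X_j;\R)$, with $e^x$ standing for $h\mapsto e^{x\cdot h}$. The polynomial $\Delta$ is positive on the positive reals, so by Theorem~\ref{numerical} the zero set of this function is $u^\perp\cup v^\perp$. Since $u$ and $v$ are primitive, $f_*$ permutes the classes $\pm u,\pm v$.

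By Lemma~\ref{topology} there is a line bundle $w$ on $X_k$ that is odd on both $u$ and $v$. Then $f^*w$ has the same property. The standard cross-section of $X_j$ and the preimage of that of $X_k$ are both admissible for $f^*w$. Lemma~\ref{invariance} and Theorem~\ref{yangmills} now give
$$2\,d(K^*)^j\,d(K)^{n-j}=2\,d(K^*)^k\,d(K)^{n-k}.$$
By Theorem~\ref{gap}, $j=k$. For $n=1$ the two dimensions are $2d(K)\le6$ and $2d(K^*)\geq10$.
\end{proof}

\begin{remark}
Rational coefficients do not change the dimension in Theorem~\ref{monopole}. It is at most $3^n$ by the universal coefficient theorem. The alternating traces $s_l$ of the powers of $F$ have integer coefficients, and the Hankel determinant $\det(s_{p+q})_{1\le p,q\le3^n}$ is nonzero mod $2$. So the dimension is also at least $3^n$.
\end{remark}

\end{document}
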